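\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}^N}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\vu}{\vec{u}}
\newcommand{\EMPH}[1]{\medskip\noindent\textit{#1}.}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}
\numberwithin{equation}{section}

\title[Global solutions of superconformal wave equations]{Self-similar resolution and scattering for global solutions of the focusing superconformal wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We describe the global, compactly supported solutions of the focusing wave equation for all powers between the conformal and the Sobolev exponents, with no assumption of symmetry, size or boundedness. They resolve into finite sums of self-similar solutions, and they scatter in the energy space. The self-similar terms are absent exactly when the critical norm stays bounded, and they are present at the threshold of blow-up.
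\end{abstract}

\maketitle

\section{Introduction}
This note concerns the large time behaviour of real-valued solutions of
\begin{equation}
\label{CP}
\left\{\begin{aligned}
\partial_t^2u-\Delta u&=f(u):=|u|^{p-1}u,\quad x\in\RR^N,\\
(u,\partial_tu)_{\restriction t=t_0}&=(u_0,u_1)\in H^1\times L^2,
\end{aligned}\right.
\end{equation}
where $N\in\{3,4,5\}$ and
\begin{equation}
\label{range}
1+\frac{4}{N-1}<p<1+\frac{4}{N-2}.
\end{equation}
Let
$$a=\frac{2}{p-1},\qquad s_c=\frac N2-a,\qquad q=\frac{N+1}{a}.$$
The scaling $u\mapsto\lambda^au(\lambda t,\lambda x)$ preserves the equation, the norm of the critical space $\dot H^{s_c}\times\dot H^{s_c-1}$, and the norm of $L^q_{t,x}$. Condition \eqref{range} means $\frac12<s_c<1$. We assume throughout that the data are supported in a ball $\{|x|\le R\}$, and we take $t_0=R+1$. Then
\begin{equation}
\label{supp}
\supp u\subset\{|x|\le t-1\}.
\end{equation}
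A solution is called \emph{global} if it is defined on $[t_0,\infty)$.

Small solutions scatter \cite{LS}, and solutions of negative energy blow up \cite{Le}. For the energy-critical power, bounded solutions are known to resolve into solitons along a sequence of times \cite{DJKM}. In the range \eqref{range} there is no soliton, and the available results on large solutions are conditional. A radial solution that stays bounded in the critical space scatters \cite{Sh,Ro,DY}. Without symmetry, this is known for the defocusing equation in dimension $3$ \cite{DLMM}. For the focusing equation, it is known that a solution with data in $H^1\times L^2$ that blows up in finite time is unbounded in the critical space \cite{KSV}.

These results do not say whether a global solution can be unbounded in the critical space, nor how it would behave. At the conformal endpoint $N=p=3$, the simulations of \cite{BZ} indicate that the threshold of blow-up consists of global, asymptotically self-similar solutions, and such solutions are constructed in \cite{DZ,DN}. To our knowledge, no classification of global solutions is available in the range \eqref{range}, even for smooth, compactly supported, radial data. We give one here.

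Let $\HH=\{t^2-|x|^2=1,\ t>0\}$ be the hyperbolic space, $d$ its distance, $o=(1,0)$, and $r(y)=d(o,y)$. We write $\Lambda_y$ for the Lorentz boost that sends $o$ to $y\in\HH$. Inside the light cone, let
\begin{equation}
\label{var}
(t,x)=e^{\tau}y,\quad y\in\HH,\qquad w(\tau,y)=e^{a\tau}u(t,x).
\end{equation}
If $u$ is global, then $w$ is defined for $\tau\ge\tau_0:=\log t_0$ and solves
\begin{equation}
\label{eqw}
\partial_\tau^2w+\gamma\partial_\tau w-\Delta_{\HH}w-\mu w=f(w),\qquad \gamma=2s_c-1,\quad \mu=\frac{(N-1)^2-\gamma^2}{4}.
\end{equation}
Here $0<\gamma<1$. The spectrum of $-\Delta_{\HH}$ begins at $(N-1)^2/4$, so that
$$\|g\|_*^2=\int_{\HH}|\nabla g|^2-\mu g^2$$
defines an equivalent norm on $H^1(\HH)$. The self-similar energy is
$$\EE(\tau)=\frac12\|\partial_\tau w\|_{L^2}^2+\frac12\|w\|_*^2-\frac1{p+1}\int_{\HH}|w|^{p+1}.$$
We denote by $\Sigma$ the set of nonzero $Q\in H^1(\HH)$ such that $-\Delta_{\HH}Q-\mu Q=f(Q)$. It contains a positive ground state \cite{MS} and infinitely many excited states \cite{BS}. Each $Q\in\Sigma$ gives a self-similar solution $U_Q=e^{-a\tau}Q(y)$ of the wave equation, which we extend by $0$ outside the cone. It decays like $t^{-a}$, more slowly than free waves. Its Lorentz transforms correspond to the translates of $Q$.

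The main result is the following resolution into self-similar solutions.

\begin{theo}
\label{T:main}
Let $u$ be a global solution of \eqref{CP}. Then $\EE(\tau)$ decreases to a limit $\EE_\infty\ge0$. Every sequence $\tau_n\to\infty$ has a subsequence for which there exist $J\ge0$, $Q_1,\dots,Q_J\in\Sigma$ and points $y_{j,n}\in\HH$ such that
\begin{equation}
\label{res}
\Big\|w(\tau_n)-\sum_{j=1}^JQ_j\circ\Lambda_{y_{j,n}}^{-1}\Big\|_{H^1(\HH)}+\|\partial_\tau w(\tau_n)\|_{L^2(\HH)}\longrightarrow0.
\end{equation}
Moreover $d(y_{j,n},y_{k,n})\to\infty$ for $j\ne k$, $r(y_{j,n})/\tau_n\to0$, and
$$\EE_\infty=\frac{p-1}{2(p+1)}\sum_{j=1}^J\|Q_j\|_*^2.$$
\end{theo}

Since the sequence is arbitrary, this describes the solution at all large times. In the original variables it has the following consequence.

\begin{theo}
\label{T:scat}
Let $u$ be a global solution of \eqref{CP}. There is a solution $u_L$ of the free wave equation such that
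\begin{equation}
\label{scat}
\lim_{t\to\infty}\|\vu(t)-\vu_L(t)\|_{\dot H^1\times L^2}=0.
\end{equation}
Furthermore, one of the following holds.
\begin{enumerate}
\item[(a)] $\EE_\infty=0$, $u\in L^q([t_0,\infty)\times\RR^N)$, and \eqref{scat} also holds in the critical space.
\item[(b)] $\EE_\infty>0$, $u\notin L^q([t_0,\infty)\times\RR^N)$, and $\limsup_{t\to\infty}\|u(t)\|_{\dot H^{s_c}}=\infty$.
\end{enumerate}
\end{theo}

Thus a compactly supported solution either blows up in finite time or scatters in the energy space. Combined with \cite{KSV}, Theorem \ref{T:scat} also removes the radial assumption from the conditional scattering results quoted above, for compactly supported data of finite energy. The last theorem shows that case (b) occurs, even for smooth data.

\begin{theo}
\label{T:thr}
In the space of data $(u_0,u_1)\in H^1\times L^2$ supported in $\{|x|\le R\}$, let $\mathcal G$ be the set of data with a global solution, and $\mathcal S\subset\mathcal G$ the set for which \emph{(a)} holds. Then $\mathcal G$ is closed and $\mathcal S$ is open. In particular, all data in $\partial\mathcal G\cup\partial\mathcal S$ give global solutions of type \emph{(b)}. If $u_0\neq0$, there is $\lambda>0$ such that $\lambda(u_0,u_1)\in\partial\mathcal S$.
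\end{theo}

We do not prove that $J$ and the profiles $Q_j$ are independent of the subsequence. For the energy-critical equation, a counterexample to resolution with fixed profiles is given in \cite{CHS}. We also do not treat data without compact support.

The starting point is an idea of Duyckaerts, Kenig and Merle \cite{DKM}. The self-similar Lyapunov functional is a tool for the study of blow-up \cite{MZ,KM}. They observed that if the solution is supported in a cone, and the vertex is moved so that the support stays strictly inside, then the functional is exactly monotone up to infinite time, where it can be compared with a virial identity. They used this for energy-critical solutions with the compactness property. We apply it to arbitrary global solutions in the range \eqref{range}. We evaluate the functional on hyperboloids (compare \cite{Ta}), which makes it Lorentz invariant.

Equation \eqref{eqw} resembles the damped Klein--Gordon equation, and the extraction of the profiles follows the scheme known in that setting \cite{Fe,BRS}. Theorem \ref{T:thr} has a parabolic model in \cite{Ka}. Two further estimates are needed. First, the virial identity bounds $w$ only on average in $\tau$, and Cazenave's argument for pointwise bounds \cite{Ca} requires $p\le\frac N{N-2}$, which excludes \eqref{range}. We use instead the fact, known in relativity as the null energy condition, that the flux of null momentum through a null hyperplane is nonnegative whatever the potential. Second, the functional would allow the profiles to be boosted so much that they carry a fixed amount of the usual energy. We exclude this with exponential weights, in the manner of Davies \cite{Da}.

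Theorems \ref{T:main}, \ref{T:scat} and \ref{T:thr} are proved in Sections \ref{S:main}, \ref{S:scat} and \ref{S:thr} respectively.

\EMPH{Notation and standard facts} We write $\vu=(u,\partial_tu)$, $\partial u=\nabla_{t,x}u$, $\Box=\partial_t^2-\Delta$, and
$$q_0=\frac{2(N+1)}{N-1}<q<q_1=\frac{2(N+1)}{N-2}.$$
A solution is a function such that $\vu$ is continuous in time with values in $H^1\times L^2$, and $u\in L^p_tL^{2p}_x$ on compact time intervals. Solutions in a space-time cylinder are defined in the same way. We use the standard local theory \cite{GV,LS}: the existence time is bounded below in terms of the norm of the data, the flow is continuous, $u\in L^{q_1}_{t,x}$ locally in time, uniqueness holds in domains of dependence, and the energy
$$E(\vu)=\int_{\RR^N}\frac12|\partial u|^2-\frac1{p+1}|u|^{p+1}$$
is conserved. By Duhamel's formula, a solution is a superposition of truncated free waves of finite energy. Hence it has traces in the energy space on compact pieces of spacelike hypersurfaces, and its Lorentz transforms are locally solutions (compare \cite{KM}). The multiplier identities below are justified by smooth approximation of the data in $H^1\times L^2$ and of $f(u)$ in $L^1_tL^2_x$.

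\section{Resolution into self-similar solutions}
\label{S:main}
Throughout this section $u$ is a global solution, and integrals without a specified domain are over $\HH$. Since $t-|x|=e^{\tau-r}$, \eqref{supp} says that $w(\tau)$ is supported in $\{r\le\tau\}$. In particular $(w,\partial_\tau w)$ is continuous with values in $H^1(\HH)\times L^2(\HH)$. Let
\begin{gather*}
e(w)=(\partial_\tau w)^2+|\nabla w|^2+w^2,\qquad \NN=\int e(w),\\
P=\int|w|^{p+1},\qquad \MM=\int w\,\partial_\tau w+\frac\gamma2w^2.
\end{gather*}
Then $|\MM|\le\NN$. Multiplying \eqref{eqw} by $\partial_\tau w$ and by $w$, we find
\begin{align}
\label{dE}
\EE'&=-\gamma\|\partial_\tau w\|_{L^2}^2,\\
\label{dM}
\MM'&=\|\partial_\tau w\|_{L^2}^2-\|w\|_*^2+P\\
\notag
&=\tfrac{p+3}2\|\partial_\tau w\|_{L^2}^2+\tfrac{p-1}2\|w\|_*^2-(p+1)\EE.
\end{align}
Theorem \ref{T:main} is a consequence of two estimates, whose proofs are postponed to Subsection \ref{SS:var}.

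\begin{prop}
\label{P:bound}
We have $\EE\ge0$ and $\sup_{\tau\ge\tau_0}\NN(\tau)<\infty$. Moreover, there is $C$ such that for every open set $\Omega\subset(\tau_0+2,\infty)\times\HH$,
\begin{equation}
\label{Lq}
\iint_\Omega|w|^q\le C\iint_{\Omega^+}e(w),
\end{equation}
where $\Omega^+$ is the union of the sets $(\tau-2,\tau+2)\times B(y,2)$ over $(\tau,y)\in\Omega$.
\end{prop}

\begin{prop}
\label{P:loc}
For every $\eps>0$,
$$\int_{\tau_0}^\infty\int_{\{r\ge\eps\tau\}}\big(e(w)+|w|^q\big)\,dy\,d\tau<\infty.$$
\end{prop}

\subsection{Proof of the main result}
By \eqref{dE} and Proposition \ref{P:bound}, $\EE$ decreases to a limit $\EE_\infty\ge0$, and
\begin{equation}
\label{diss}
\int_{\tau_0}^\infty\|\partial_\tau w\|_{L^2}^2\,d\tau<\infty.
\end{equation}
Interpolating with the bound in $H^1$, we obtain for every $L>0$
\begin{equation}
\label{slow}
\lim_{\tau\to\infty}\sup_{|\sigma|\le L}\|w(\tau+\sigma)-w(\tau)\|_{L^2\cap L^{p+1}}=0.
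\end{equation}

\EMPH{Step 1: limits of the norms} By \eqref{dM},
$$\MM'+2\EE=2\|\partial_\tau w\|_{L^2}^2+\tfrac{p-1}{p+1}P.$$
We average this over $[\tau,\tau+L]$, and let $\tau\to\infty$ and then $L\to\infty$. Since $\MM$ is bounded, \eqref{diss} and \eqref{slow} show that $P(\tau)\to P_\infty:=\frac{2(p+1)}{p-1}\EE_\infty$. The definition of $\EE$ then gives
\begin{equation}
\label{norms}
\lim_{\tau\to\infty}\Big(\|\partial_\tau w\|_{L^2}^2+\|w\|_*^2\Big)=2\EE_\infty+\tfrac2{p+1}P_\infty=P_\infty.
\end{equation}

\EMPH{Step 2: weak limits are stationary} Let $\tau_n\to\infty$ and $y_n\in\HH$, and suppose that $w(\tau_n)\circ\Lambda_{y_n}\rightharpoonup Q$ in $H^1$. By \eqref{slow} and Rellich's theorem,
\begin{equation}
\label{conv}
w(\tau_n+\sigma,\Lambda_{y_n}y)\longrightarrow Q(y)\quad\text{in }L^{p+1}_{\rm loc}(\RR_\sigma\times\HH).
\end{equation}
Passing to the limit in \eqref{eqw}, we see that $Q=0$ or $Q\in\Sigma$. For $Q\in\Sigma$ we have $\|Q\|_*^2=\int|Q|^{p+1}$, so that $\|Q\|_*\ge c>0$ by Sobolev's inequality.

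\EMPH{Step 3: extraction of the profiles} We use Lions' concentration-compactness argument, and pass to subsequences freely. Suppose that $J\ge0$ profiles $Q_j\in\Sigma$ have been found, with $w(\tau_n)\circ\Lambda_{y_{j,n}}\rightharpoonup Q_j$ and $d(y_{j,n},y_{k,n})\to\infty$ for $j\ne k$. Let
$$h_n=w(\tau_n)-\sum_{j=1}^JQ_j\circ\Lambda_{y_{j,n}}^{-1}.$$
Then $h_n\circ\Lambda_{y_{j,n}}\rightharpoonup0$ for each $j$, and therefore
\begin{equation}
\label{pyth}
\|w(\tau_n)\|_*^2=\sum_{j=1}^J\|Q_j\|_*^2+\|h_n\|_*^2+o(1).
\end{equation}
Sobolev's inequality on unit balls, integrated with respect to the center, gives
$$\int|h_n|^{p+1}\le C\|h_n\|_{H^1}^2\sup_y\|h_n\|_{L^{p+1}(B(y,1))}^{p-1}.$$
If $h_n$ does not tend to $0$ in $L^{p+1}$, there are thus points $y_n$ such that $h_n\circ\Lambda_{y_n}\rightharpoonup Q\ne0$. Necessarily $d(y_n,y_{j,n})\to\infty$ for each $j$. Hence $w(\tau_n)\circ\Lambda_{y_n}\rightharpoonup Q$, and $Q$ is a further profile by Step 2. By \eqref{pyth} and the lower bound on $\|Q\|_*$, the process stops. So we may assume that $h_n\to0$ in $L^{p+1}$.

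\EMPH{Step 4: conclusion} Since the centers separate,
$$P_\infty=\sum_j\int|Q_j|^{p+1}=\sum_j\|Q_j\|_*^2.$$
This is the formula for $\EE_\infty$. Comparing \eqref{norms} with \eqref{pyth}, we obtain \eqref{res}.

Finally, suppose that $r(y_{j,n})\ge2\eps\tau_n$ along a subsequence. For each $L$, the set $[\tau_n,\tau_n+1]\times B(y_{j,n},L)$ is contained in $\{r\ge\eps\tau\}$ for large $n$. Proposition \ref{P:loc} and \eqref{conv} then give $Q_j=0$, which is false. \qed

\subsection{Estimates in self-similar variables}
\label{SS:var}
We first localize \eqref{dE} and \eqref{dM}. For a positive, bounded, Lipschitz function $\psi$ on $\HH$, let $\EE_\psi$, $\MM_\psi$, $\NN_\psi$ be defined like $\EE$, $\MM$, $\NN$, with the measure $\psi\,dy$ in place of $dy$. Again $|\MM_\psi|\le\NN_\psi$.

\begin{lemma}
\label{L:weight}
There are $c_1,\delta_0>0$ such that, if $|\nabla\psi|\le\delta\psi$ with $0\le\delta\le\delta_0$, then
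\begin{equation}
\label{wineq}
\EE_\psi'\le\frac{\delta^2}{4\gamma}\NN_\psi,\qquad \MM_\psi'\ge c_1\NN_\psi-(p+1)\EE_\psi.
\end{equation}
\end{lemma}
\begin{proof}
The multipliers $\psi\partial_\tau w$ and $\psi w$ give
\begin{align*}
\EE_\psi'&=-\gamma\int\psi(\partial_\tau w)^2-\int\partial_\tau w\,\nabla\psi\cdot\nabla w,\\
\MM_\psi'&=\int\psi\Big(\tfrac{p+3}2(\partial_\tau w)^2+\tfrac{p-1}2\big(|\nabla w|^2-\mu w^2\big)\Big)-(p+1)\EE_\psi-\int w\nabla\psi\cdot\nabla w.
\end{align*}
The first inequality follows from Young's inequality. For the second, we use $\|\psi^{1/2}w\|_*^2\ge c\|\psi^{1/2}w\|_{H^1}^2$ and absorb the terms containing $\nabla\psi$, which are $O(\delta\NN_\psi)$.
\end{proof}

\begin{lemma}
\label{L:aver}
We have $\EE\ge0$ and $\displaystyle\sup_{\tau\ge\tau_0}\int_\tau^{\tau+1}(\NN+P)<\infty$.
\end{lemma}
\begin{proof}
We first show, by Levine's concavity method \cite{Le}, that $\MM$ cannot tend to $+\infty$. Suppose that it does. Then $\NN\to\infty$ as well. Let
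$$\Phi=\frac12\|w\|_{L^2}^2+\frac\gamma2\int_{\tau_0}^\tau\|w\|_{L^2}^2,\qquad D=\|\partial_\tau w\|_{L^2}^2+\gamma\int_{\tau_0}^\tau\|\partial_\tau w\|_{L^2}^2,$$
so that $\Phi'=\MM$. By \eqref{dE} and \eqref{dM}, for large $\tau$,
$$\Phi''\ge\tfrac{p+7}4D+c\NN-(p+1)\EE(\tau_0)\ge\tfrac{p+7}4D.$$
By the Cauchy--Schwarz inequality,
$$\Big(\Phi'-\frac\gamma2\|w(\tau_0)\|_{L^2}^2\Big)^2=\Big(\int w\,\partial_\tau w+\gamma\int_{\tau_0}^\tau\int w\,\partial_\tau w\Big)^2\le2\Phi D\le\frac8{p+7}\Phi\Phi''.$$
Since $\Phi'\to\infty$ and $p>1$, there is $\theta>0$ such that $\Phi\Phi''\ge(1+\theta)(\Phi')^2$ for large $\tau$. Then $\Phi^{-\theta}$ is positive, concave and strictly decreasing on a half-line, which is impossible.

Now \eqref{wineq} with $\psi=1$ gives
\begin{equation}
\label{dM2}
\MM'\ge c_1\NN-(p+1)\EE\ge c_1|\MM|-(p+1)\EE.
\end{equation}
If $\EE$ were negative at some time, $\MM'$ would afterwards be bounded below by a positive constant, and $\MM$ would tend to $+\infty$. Hence $0\le\EE\le\EE(\tau_0)$.

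Let $M_0=(p+1)\EE(\tau_0)/c_1$. By \eqref{dM2}, $\MM$ tends to $+\infty$ if it ever exceeds $M_0$, and it increases whenever it is below $-M_0$. So $\MM$ is bounded, and integrating \eqref{dM2} we bound $\int_\tau^{\tau+1}\NN$. Finally $P\le C\NN$, because $\EE\ge0$.
\end{proof}

The next lemma turns averaged bounds into pointwise ones. It is stated in the variables $z=(t,x)$. Let $\CC_h(z)=z+(-h,h)\times B_h$ and $\CC_h=\CC_h(0)$. For such a cylinder $\CC$, let
$$\|u\|_{X(\CC)}=\|u\|_{L^p_tL^{2p}_x(\CC)}+\|u\|_{L^{q_1}(\CC)}+\sup_\Gamma\big\||\partial u|+|u|\big\|_{L^2(\Gamma\cap\CC)},$$
where $\Gamma$ ranges over the smooth graphs $t=g(x)$ with $|\nabla g|\le\frac12$.

\begin{lemma}
\label{L:int}
There are $C,K$, depending only on $N$ and $p$, such that every solution $u$ in $\CC_2$ satisfies
$$\|u\|_{X(\CC_1)}\le CM^{1/2}(1+M)^K,\qquad M=\iint_{\CC_2}|\partial u|^2+u^2+|u|^{p+1}.$$
\end{lemma}
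\begin{proof}
Let $\bar z=(\bar t,\bar x)\in\CC_1$ and $0<h\le\frac12$.

\EMPH{Step 1: flux through null hyperplanes} We show that
\begin{equation}
\label{morrey}
\iint_{\CC_h(\bar z)}|\partial u|^2\le ChM.
\end{equation}
For $\omega\in S^{N-1}$, let $\ell=\partial_t+\omega\cdot\nabla$ and
$$\mathcal L=\tfrac12\big((\partial_tu)^2-|\nabla u|^2\big)+\tfrac1{p+1}|u|^{p+1}.$$
Multiplying the equation by $\ell u$, we obtain $\partial_tj_0+\Div j=0$, where
$$j_0=\partial_tu\,\ell u-\mathcal L,\qquad j=-\nabla u\,\ell u-\omega\mathcal L.$$
The nonlinear term cancels in the combination
$$j_0-\omega\cdot j=(\ell u)^2.$$
Fix a nonnegative $\chi\in C_0^\infty(\CC_2)$ equal to $1$ on $\CC_{3/2}$, and let $G(s)=\max(-2h,\min(s,2h))$. We test the conservation law with $\chi\,G\big(t-\bar t-\omega\cdot(x-\bar x)\big)$ and get
$$\iint_{\CC_h(\bar z)}(\ell u)^2\le\iint\chi\,G'\,(\ell u)^2=-\iint G\,(j_0\partial_t\chi+j\cdot\nabla\chi)\le ChM.$$
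Summing over $\omega=\pm e_1,\dots,\pm e_N$ gives \eqref{morrey}.

\EMPH{Step 2: the $L^2$ norm} Let $m_h$ be the mean of $u$ on $\CC_h(\bar z)$. By Poincar\'e's inequality and \eqref{morrey},
$$|m_{h'}-m_h|\le CM^{1/2}h^{-(N-2)/2}\quad\text{for }h/2\le h'\le h.$$
Since $N\ge3$ and $|m_{1/2}|\le CM^{1/2}$, it follows that $|m_h|\le CM^{1/2}h^{-(N-2)/2}$. Using Poincar\'e's inequality again, $\iint_{\CC_h(\bar z)}u^2\le Ch^3M$. Thus the solution $u_h(z)=h^au(\bar z+hz)$ satisfies
$$\iint_{\CC_1}|\partial u_h|^2+u_h^2\le CMh^{2-2s_c}.$$

\EMPH{Step 3: small data theory} We take $h=c(1+M)^{-1/(2-2s_c)}$ with $c$ small. There is a time $|t_*|\le\frac18$ at which
$$\|\vu_h(t_*)\|_{H^1\times L^2(B_1)}^2\le CMh^{2-2s_c},$$
and this quantity is small. We extend these data to $\RR^N$. The corresponding solution exists for $|t|\le1$, and it coincides with $u_h$ on $\CC_{1/4}$. By the Strichartz and energy estimates, $\|u_h\|_{X(\CC_{1/4})}\le CM^{1/2}$. We undo the scaling and cover $\CC_1$ by $Ch^{-N-1}$ cylinders $\CC_{h/4}(\bar z)$. Both operations lose only a power of $h$, that is, a power of $1+M$.
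\end{proof}

\begin{proof}[Proof of Proposition \ref{P:bound}]
For $\tau\ge\tau_0+1$ and $y\in\HH$, let
$$m(\tau,y)=\int_{\tau-1}^{\tau+1}\int_{B(y,1)}e(w)+|w|^{p+1}.$$
By Lemma \ref{L:aver}, $m$ is bounded. The function $z\mapsto e^{a\tau}u(e^\tau\Lambda_yz)$ is a solution in $\CC_{1/10}(o)$. In the variables \eqref{var} it becomes $w(\tau+\cdot,\Lambda_y\,\cdot)$. On this fixed cylinder the change of variables is smooth, and the hyperboloids have slope less than $\frac12$. Hence Lemma \ref{L:int}, suitably rescaled, provides $c_0\in(0,1)$ and $C$, independent of $(\tau,y)$, such that
\begin{equation}
\label{cell}
\int_{B(y,c_0)}e(w)(\tau)+\Big(\int_{\tau-c_0}^{\tau+c_0}\int_{B(y,c_0)}|w|^{q_1}\Big)^{2/q_1}\le Cm(\tau,y).
\end{equation}
Integrating the bound on the first term over $y\in\HH$, we obtain
$$\NN(\tau)\le C\int_{\tau-1}^{\tau+1}(\NN+P)\le C.$$

By this bound and Sobolev's inequality, the term $|w|^{p+1}$ in $m$ is controlled by the term $e(w)$. Since $2<q<q_1$ and $m$ is bounded, \eqref{cell} implies
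$$\int_{\tau-c_0}^{\tau+c_0}\int_{B(y,c_0)}|w|^q\le Cm(\tau,y)^{q/2}\le C\int_{\tau-1}^{\tau+1}\int_{B(y,1)}e(w).$$
We integrate over all $(\tau,y)$ for which the domain on the left meets $\Omega$. This gives \eqref{Lq}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:loc}]
Let $A=(p+1)/(\gamma c_1)$. Choose $0<\delta\le\min(\delta_0,\eps/A)$ so small that $\lambda:=A\delta^2\le c_1/4$. For $L>0$, let $\psi=e^{\delta\min(r,L)}$. By Proposition \ref{P:bound}, the functions $\EE_\psi$, $\MM_\psi$, $\NN_\psi$ are bounded in $\tau$. Their values at $\tau_0$ are bounded by a constant $C_0$ independent of $L$, because $w(\tau_0)$ has compact support.

Write $\langle g\rangle=\int_{\tau_0}^\infty e^{-\lambda\tau}g(\tau)\,d\tau$. Multiplying \eqref{wineq} by $e^{-\lambda\tau}$ and integrating by parts, we get
\begin{align*}
\lambda\langle\EE_\psi\rangle&\le C_0+\frac{\delta^2}{4\gamma}\langle\NN_\psi\rangle,\\
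c_1\langle\NN_\psi\rangle&\le C_0+\lambda\langle\NN_\psi\rangle+(p+1)\langle\EE_\psi\rangle.
\end{align*}
By the choice of $A$ and $\delta$, it follows that
$$\frac{c_1}2\langle\NN_\psi\rangle\le C_0\Big(1+\frac{p+1}\lambda\Big).$$
Letting $L\to\infty$, we conclude that
$$\int_{\tau_0}^\infty\int e^{\delta r-A\delta^2\tau}e(w)<\infty.$$
The exponent is nonnegative on $\{r\ge\eps\tau\}$, which proves the bound on $e(w)$.

The bound on $|w|^q$ for large $\tau$ follows from \eqref{Lq} and the bound on $e(w)$ with $\eps/2$ in place of $\eps$. On bounded intervals of $\tau$ it follows from the local theory, since the corresponding part of $\supp u$ is bounded.
\end{proof}

\section{Scattering and the critical norm}
\label{S:scat}
We turn to Theorem \ref{T:scat}. Since $dt\,dx=e^{(N+1)\tau}d\tau\,dy$, we have
\begin{equation}
\label{invq}
|u|^q\,dt\,dx=|w|^q\,d\tau\,dy.
\end{equation}
The following consequence of the Strichartz estimates is standard. Its proof is recalled in the appendix.

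\begin{claim}
\label{C:str}
Let $I=[t_1,t_2)$ with $t_2\le\infty$, and $A>0$. All norms below are taken on $I\times\RR^N$.
\begin{enumerate}
\item[(i)] If $\Box v=Vv$, $v\in L^{q_0}$ locally in time, and $\|V\|_{L^{(N+1)/2}}\le A$, then
$$\|v\|_{L^{q_0}}\le C(A)\|\vec v(t_1)\|_{\dot H^{1/2}\times\dot H^{-1/2}}.$$
\item[(ii)] If $\Box v=f(v)+g$, $\Box v\in L^1_tL^2_x$ locally in time, and $\|v\|_{L^q}\le A$, then
$$\sup_I\|\vec v\|_{\dot H^1\times L^2}+\|v\|_{L^{q_1}}\le C(A)\big(\|\vec v(t_1)\|_{\dot H^1\times L^2}+\|g\|_{L^1_tL^2_x}\big).$$
\end{enumerate}
If $t_2=\infty$ and the right-hand side is finite, then $v$ scatters to a free wave, in $\dot H^{1/2}\times\dot H^{-1/2}$ in case \emph{(i)} and in $\dot H^1\times L^2$ in case \emph{(ii)}.
\end{claim}

We also need to know that the self-similar solutions do not belong to the critical space. The last step of the proof is the convexity argument of \cite[Section 3]{DKM}.

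\begin{lemma}
\label{L:U}
If $Q\in\Sigma$, then $Q$ is bounded and $U_Q(1)\notin\dot H^{s_c}(\RR^N)$.
\end{lemma}
\begin{proof}
\EMPH{Step 1: behaviour at the cone} By elliptic regularity, $Q$ is $C^2$ and tends to $0$ at infinity. Fix $b\in(\frac{N-1}2,N-1-a)$ and let $\mu'=b(N-1-b)$. Then $\mu<\mu'<(N-1)^2/4$, $e^{-br}\in H^1(\HH)$, and $-\Delta_{\HH}e^{-br}\ge\mu'e^{-br}$ for $r>0$.

Choose $r_0$ such that $\mu+|Q|^{p-1}\le\mu'$ for $r\ge r_0$, and $C$ such that $|Q|\le Ce^{-br}$ for $r\le r_0$. The functions $h_\pm=(\pm Q-Ce^{-br})_+$ satisfy $\int|\nabla h_\pm|^2\le\mu'\int h_\pm^2$, and so they vanish. Thus $|Q|\le Ce^{-br}$.

Since $b>a$, the function $U=U_Q=t^{-a}(\cosh r)^aQ$ is continuous on $\{t>0\}$, vanishes on the cone, and satisfies $|U|\le Ct^{-a}$. It solves $\Box U=f(U)$ across the cone. Indeed, let $\varphi$ be a test function, and let $\chi$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\chi_\eta=\chi((t-|x|)/\eta)$. Since the level sets of $t-|x|$ are characteristic, $\Box(\varphi\chi_\eta)-\chi_\eta\Box\varphi$ is $O(1/\eta)$. It is supported in a layer of width $\eta$ along the cone, on which $U=o(1)$ as $\eta\to0$.

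\EMPH{Step 2: finite energy} Suppose that $U(1)\in\dot H^{s_c}$. By self-similarity and compactness of the support, $\partial_tU(1)=-(a+x\cdot\nabla)U(1)$ belongs to $\dot H^{s_c-1}$. Let $S(t)$ be the free evolution, and let
$$D_t(g_0,g_1)=\big(t^{-a}g_0(\cdot/t),\,t^{-a-1}g_1(\cdot/t)\big),$$
which is an isometry of the critical space. Then
$$S(-t)\vec U(t)=D_tS(-1)\vec U(1)\rightharpoonup0\quad\text{as }t\to\infty.$$
Since $\|f(U(t))\|_{L^2}=Ct^{s_c-2}$ is integrable at infinity, Duhamel's formula gives
$$\vec U(1)=-\int_1^\infty S(1-t)\big(0,f(U(t))\big)\,dt\in\dot H^1\times L^2.$$

\EMPH{Step 3: convexity} Thus $U$ is a solution of finite energy. Its energy is conserved and is proportional to $t^{2s_c-2}$, so it is zero. Then $Y(t)=\int U^2\,dx$ satisfies
$$Y''=(p+3)\int(\partial_tU)^2+(p-1)\int|\nabla U|^2,$$
and hence $(Y')^2\le YY''$. This is false for $Y=Y(1)t^{2s_c}$ with $Y(1)>0$.
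\end{proof}

\begin{proof}[Proof of Theorem \ref{T:scat}]
Let $\eps\in(0,1)$, let $\chi$ be as in the preceding proof with $0\le\chi\le1$, and put
$$\zeta(t,x)=\chi\big(t^{\eps-1}(t-|x|)\big).$$
This function is smooth for $t\ge t_1$, if $t_1\ge t_0$ is large.

\EMPH{Step 1: the inner region} We show that, if $\eps$ is small enough,
\begin{equation}
\label{inner}
\Box(\zeta u),\ \ \mathbf 1_{\{\zeta\ne0\}}f(u)\ \in L^1([t_1,\infty),L^2).
\end{equation}
Below, $K$ denotes various constants that depend only on $N$ and $p$. For large $T$, let $u_T(z)=T^au(Tz)$ and $\zeta_T(z)=\zeta(Tz)$. For $1\le t\le2$, the first two derivatives of $\zeta_T$ are $O(T^{2\eps})$, and $\zeta_T$ is supported in the first of the two sets
$$\Omega_T=\{1\le t\le2,\ t-|x|\ge T^{-\eps}\},\qquad \Omega_T'=\{\tfrac12\le t\le3,\ t-|x|\ge\tfrac12T^{-\eps}\}.$$
In the variables \eqref{var}, $u_T$ corresponds to $w(\cdot+\log T)$, and
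$$|\partial u_T|\le Ce^{-(a+1)\tau}\cosh r\;e(w)^{1/2}(\tau+\log T,y).$$
On $\Omega_T'$ we have $\frac12T^{-\eps/2}\le e^\tau\le3$ and $\cosh r\le6T^{\eps/2}$. Hence Proposition \ref{P:bound} gives
$$\iint_{\Omega_T'}|\partial u_T|^2+u_T^2+|u_T|^{p+1}\le CT^{K\eps}.$$
We cover $\Omega_T$ by $CT^{(N+1)\eps}$ cylinders $\CC_h(z)$ with $z\in\Omega_T$ and $h=T^{-\eps}/8$. Their doubles are contained in $\Omega_T'$. Lemma \ref{L:int}, rescaled to each of them, yields
$$\|u_T\|_{L^p_tL^{2p}_x(\Omega_T)}\le CT^{K\eps}.$$
Therefore $\Box(\zeta_Tu_T)$ and $\mathbf 1_{\Omega_T}f(u_T)$ are $O(T^{K\eps})$ in $L^1([1,2],L^2)$. After scaling back, the two functions in \eqref{inner} are $O(T^{s_c-1+K\eps})$ in $L^1([T,2T],L^2)$. We fix $\eps$ so that the exponent is negative, and sum over dyadic $T$.

\EMPH{Step 2: scattering in the energy space} By \eqref{inner}, $\zeta u$ scatters in $\dot H^1\times L^2$. The function $v=(1-\zeta)u$ solves $\Box v=f(v)+g$, where
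$$g=f(u)-f(v)-\Box(\zeta u)\in L^1([t_1,\infty),L^2).$$
On the support of $v$ we have $1\le t-|x|\le2t^{1-\eps}$. Hence $e^{2\tau}\ge t$ and
$$e^{2r}=\frac{t+|x|}{t-|x|}\ge\frac12t^\eps\ge\frac12e^{\eps\tau}.$$
Thus $r\ge\eps\tau/4$ on this support, outside a bounded set. By Proposition \ref{P:loc} and \eqref{invq}, $v\in L^q([t_1,\infty)\times\RR^N)$. By Claim \ref{C:str} (ii), $v$ scatters. This proves \eqref{scat}.

\EMPH{Step 3: the case $\EE_\infty=0$} By \eqref{norms}, $\NN(\tau)\to0$. For large $\tau$, \eqref{dM} and Sobolev's inequality then give
$$\MM'\le\|\partial_\tau w\|_{L^2}^2-\tfrac12\|w\|_*^2.$$
Integrating and using \eqref{diss}, we obtain $\int^\infty\NN\,d\tau<\infty$. By \eqref{Lq} and \eqref{invq}, $u\in L^q$. Compactly supported data in $H^1\times L^2$ belong to $\dot H^{1/2}\times\dot H^{-1/2}$, so Claim \ref{C:str} (i) with $V=|u|^{p-1}$ shows that $u$ scatters in this space too. The two free waves coincide, and (a) follows by interpolation.

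\EMPH{Step 4: the case $\EE_\infty>0$} We apply Theorem \ref{T:main} to the sequence of integers. Then $J\ge1$. Let $Q=Q_1$ and $y_n=y_{1,n}$. By \eqref{conv} and Fatou's lemma,
$$\liminf_{n\to\infty}\int_{\tau_n}^{\tau_n+1}\int|w|^q>0,$$
so that $u\notin L^q$.

Suppose that $u$ is bounded in $\dot H^{s_c}$. The functions $u_n(z)=e^{a\tau_n}u(e^{\tau_n}z)$ then satisfy the same bound. By \eqref{conv}, $u_n\circ\Lambda_{y_n}\to U_Q$ in $L^2_{\rm loc}$ of the open cone. After extraction, there are two possibilities.

If $y_n\to y$, then $u_n\to U_{\tilde Q}$ in $L^2_{\rm loc}$ of the open cone, where $\tilde Q=Q\circ\Lambda_y^{-1}\in\Sigma$. Since $u_n$ is supported in the cone and bounded in $L^\infty_t\dot H^{s_c}$, the convergence holds in the sense of distributions on $\{t>0\}$. Thus $U_{\tilde Q}\in L^\infty_t\dot H^{s_c}$, which contradicts Lemma \ref{L:U}.

Otherwise $y_n=(\cosh b_n,\omega_n\sinh b_n)$ with $b_n\to\infty$ and $\omega_n\to\omega\in S^{N-1}$. The vectors $\xi_n=(\tanh b_n,-\omega_n)$ converge to $\xi=(1,-\omega)$, and
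$$\Lambda_{y_n}\xi_n=(0,-\omega_n/\cosh b_n).$$
Let $\sigma>0$, and let $F$ be a compact subset of the open cone. The set $\Lambda_{y_n}F$ lies in a time interval of length at most $C\cosh b_n$. Using $\|g(\cdot+h)-g\|_{L^2}\le C|h|^{s_c}\|g\|_{\dot H^{s_c}}$ on each time slice, we obtain
$$\iint_F\big|u_n(\Lambda_{y_n}(z+\sigma\xi_n))-u_n(\Lambda_{y_n}z)\big|^2dz\le C\sigma^{2s_c}(\cosh b_n)^{1-2s_c}\longrightarrow0.$$
Hence $U_Q(z+\sigma\xi)=U_Q(z)$ for all $z$ in the open cone and all $\sigma>0$. Along this ray $t^2-|x|^2\to\infty$, so $U_Q(z+\sigma\xi)\to0$ because $Q$ is bounded. Thus $Q=0$, a contradiction. This proves (b).
\end{proof}

\section{The threshold of blow-up}
\label{S:thr}
\begin{proof}[Proof of Theorem \ref{T:thr}]
\EMPH{Step 1: $\mathcal G$ is closed} Let $u_n$ be global solutions whose data converge, and let $u$ be the solution with the limiting data. Suppose that $u$ blows up at a finite time $T_+$. By the local theory, the $\vu_n$ are uniformly bounded in $H^1\times L^2$ on some interval $[t_0,t_0+\delta]$.

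The virial identity can be written as
$$\frac12\frac{d^2}{dt^2}\int u_n^2+\frac{p+3}2E(\vu_n)=\int\frac{p+7}4(\partial_tu_n)^2+\frac{p-1}4|\nabla u_n|^2+\frac{p-1}{2(p+1)}|u_n|^{p+1}.$$
Let $\eta\in C_0^\infty((t_0,T_++2))$ be nonnegative, equal to $1$ on $[t_0+\delta/2,T_++1]$, and such that $|\eta''|\le C\eta^{2/(p+1)}$. A high power of a cutoff function has these properties. We multiply the identity by $\eta$ and integrate. The energies are bounded, and the supports of $\eta u_n$ lie in a fixed bounded set. So Young's inequality allows us to absorb $\iint\eta''u_n^2$, and
$$\sup_n\iint\eta\,\big(|\partial u_n|^2+u_n^2+|u_n|^{p+1}\big)<\infty.$$
By Lemma \ref{L:int} and a finite covering, the $\vu_n$ are uniformly bounded in $H^1\times L^2$ on $[t_0+\delta,T_+]$. By continuity of the flow, $\vu$ is bounded on $[t_0,T_+)$. This contradicts the blow-up at $T_+$.

\EMPH{Step 2: $\mathcal S$ is open} Let $u$ have data in $\mathcal S$, and let $A=\|u\|_{L^q}$. Let $\tilde u$ be a solution whose data are supported in $\{|x|\le R\}$ and lie at distance $\kappa\le1$ from those of $u$ in $H^1\times L^2$. Their distance in $\dot H^{1/2}\times\dot H^{-1/2}$ is then $O(\kappa)$.

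Consider an interval $[t_0,T)$ on which $\tilde u$ is defined and $\|\tilde u\|_{L^q}\le A+1$. On this interval, Claim \ref{C:str} (ii) bounds $u$ and $\tilde u$ in $L^{q_1}$, and Claim \ref{C:str} (i) gives $\|\tilde u-u\|_{L^{q_0}}\le C\kappa$. The constants do not depend on $T$. By interpolation, for some $\theta>0$ and for small $\kappa$,
$$\|\tilde u-u\|_{L^q}\le C\kappa^\theta\le\tfrac12.$$
By continuity in $T$, $\|\tilde u\|_{L^q}\le A+1$ on the maximal interval of existence of $\tilde u$. By Claim \ref{C:str} (ii) and \eqref{supp}, the $H^1\times L^2$ norm of $(\tilde u,\partial_t\tilde u)$ stays bounded on bounded time intervals. So $\tilde u$ is global, and it is of type (a) by Theorem \ref{T:scat}.

\EMPH{Step 3: conclusion} By Steps 1 and 2, both $\partial\mathcal G$ and $\partial\mathcal S$ are contained in $\mathcal G\setminus\mathcal S$. Clearly $0\in\mathcal S$. If $u_0\ne0$, the data $\lambda(u_0,u_1)$ have negative energy for large $\lambda$, and they do not belong to $\mathcal G$ by \cite{Le}. By connectedness, the half-line $\{\lambda(u_0,u_1),\ \lambda>0\}$ meets $\partial\mathcal S$.
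\end{proof}

\appendix
\section{Proof of Claim \ref{C:str}}
On a time interval $J$ with left endpoint $s$, the Strichartz estimate \cite{GV,LS} reads
\begin{equation}
\label{Str}
\|v\|_{L^{q_0}}+\sup_J\|\vec v\|_{\dot H^{1/2}\times\dot H^{-1/2}}\le C\big(\|\vec v(s)\|_{\dot H^{1/2}\times\dot H^{-1/2}}+\|\Box v\|_{L^{q_0'}}\big).
\end{equation}
Since $\frac1{q_0'}-\frac1{q_0}=\frac2{N+1}$, part (i) follows by dividing $I$ into a number of intervals, bounded in terms of $A$, on each of which $\|V\|_{L^{(N+1)/2}}$ is small.

For (ii), let $\delta_hF=F(t,x+h)-F(t,x)$ and
$$\|F\|_{Z_m}^2=\int_{\RR^N}\|\delta_hF\|_{L^m(J\times\RR^N)}^2\frac{dh}{|h|^{N+1}}.$$
By Plancherel's theorem,
$$\int_{\RR^N}\|\delta_h\varphi\|_{\dot H^\sigma}^2\frac{dh}{|h|^{N+1}}=c\|\varphi\|_{\dot H^{\sigma+1/2}}^2.$$
We apply \eqref{Str} to finite differences, and treat the contribution of $g$ by Duhamel's formula and Minkowski's inequality. This gives
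$$\|v\|_{Z_{q_0}}+\sup_J\|\vec v\|_{\dot H^1\times L^2}\le C\big(\|\vec v(s)\|_{\dot H^1\times L^2}+\|f(v)\|_{Z_{q_0'}}+\|g\|_{L^1_tL^2_x}\big).$$
The left-hand side is finite for compact $J$, because $\Box v\in L^1(J,L^2)$. By H\"older's inequality,
$$\|f(v)\|_{Z_{q_0'}}\le C\|v\|_{L^q}^{p-1}\|v\|_{Z_{q_0}}.$$
Dividing $I$ into intervals on which $\|v\|_{L^q}$ is small, we bound $v$ in $Z_{q_0}$ and $\vec v$ in $L^\infty(\dot H^1\times L^2)$ on $I$.

By Minkowski's inequality and the embedding of $\dot B^{1/2}_{q_0,2}$ into $L^b$, where $\frac1b=\frac1{q_0}-\frac1{2N}$, the $Z_{q_0}$ norm controls the $L^{q_0}_tL^b_x$ norm. Interpolation with $L^\infty_tL^{2N/(N-2)}_x$ gives the bound in $L^{q_1}_{t,x}$.

Finally, if $t_2=\infty$, the norms of the source terms on $[T,\infty)$ tend to $0$ as $T\to\infty$. Hence the Duhamel integrals converge in the stated spaces, and $v$ scatters. \qed

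\end{document}
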